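\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lm}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{df}[theo]{Definition}
\newtheorem{rmk}[theo]{Remark}

\def\P{\mathbb P}
\def\E{\mathbb E}
\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\eps{\varepsilon}
\def\Var{\operatorname{Var}}
\def\Cov{\operatorname{Cov}}

\title{Deviation inequalities for random walks\\ on groups with quasi-cocycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Mathieu and Sisto proved an exponential deviation inequality and a Central Limit Theorem for the word length of a random walk with exponential tail on an acylindrically hyperbolic group. We replace the action on a hyperbolic space by a cohomological condition. Besides acylindrically hyperbolic groups, it holds for groups with positive first $\ell^2$-Betti number (some of which are torsion groups), for groups with non-trivial Floyd boundary, and for non-amenable groups with an unbounded $\ell^p$-quasi-cocycle. On all these groups the exponential deviation inequality holds, and an irreducible walk with finite first moment satisfies the Central Limit Theorem if and only if it has a finite second moment. The summability required in the cohomological condition is optimal.
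\end{abstract}

\section{Introduction}

This paper is about the fluctuations of the word length along a random walk. Let $G$ be a group with a finite symmetric generating set $S$, let $d$ be the word metric, and write $|g|=d(id,g)$. The random walk driven by a probability measure $\mu$ is $Z_n=X_1\cdots X_n$, where the $X_j$ are independent with law $\mu$. We always assume that $\mu$ has a finite first moment, so that the rate of escape $\ell=\lim\E|Z_n|/n$ is finite. The Gromov product is $(x,y)_z=\frac12(d(z,x)+d(z,y)-d(x,y))$.

Suppose that $G$ is acylindrically hyperbolic, that $\mu$ has a finite exponential moment and that its support generates $G$ as a semigroup. Mathieu and Sisto \cite[Theorem 1.1]{MS} proved that the products $(id,Z_{n+m})_{Z_n}$ then have uniform exponential tails, and that $|Z_n|$ satisfies a Central Limit Theorem (C.L.T.). We extend both statements to a larger class of groups, and we find the exact moment condition for the second one.

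The class is defined as follows. Let $G$ act on functions $u:G\to\R$ by $(xu)(g)=u(x^{-1}g)$.

\begin{df}\label{df:qc}
A \textbf{gauge} is a non-zero, non-decreasing, concave function $W:[0,\infty)\to[0,\infty)$ with
\begin{equation}\label{eq:gauge}
\sum_{n\ge1}W(n)/n^2<\infty .
\end{equation}
Put $\|u\|_W=\sup_A W(\#A)^{-1}\sum_{g\in A}|u(g)|$, where $A$ ranges over the finite non-empty subsets of $G$. A map $q:G\to\R^G$ is a \textbf{quasi-cocycle} if, for some gauge $W$, each $\|q(x)\|_W$ is finite and
$$\sup_{x,y\in G}\|q(x)+xq(y)-q(xy)\|_W<\infty .$$
It is \textbf{essential on} $P\subseteq G$ if $\sup_{x\in P}\#\{g:|q(x)(g)|\ge\eps\}=\infty$ for some $\eps>0$. It is \textbf{essential} if it is essential on $G$.
\end{df}

By H\"older's inequality, the usual quasi-cocycles with values in $\ell^p(G)$, $1\le p<\infty$, are quasi-cocycles for the gauge $W(t)=t^{1-1/p}$.

\begin{theo}\label{theo:intro}
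Let $G$ be a finitely generated non-amenable group with an essential quasi-cocycle, and let $d$ be any word metric. Let $\mu$ be a probability measure with finite first moment whose support generates $G$ as a semigroup.
\begin{itemize}
\item[--] (Deviation inequality) There is an almost surely finite random variable $\Delta$ such that
$$\P[(id,Z_{n+m})_{Z_n}>t]\le\P[\Delta>t]\qquad\text{for all }n,m,t .$$
If $\mu$ has a finite exponential moment, so does $\Delta$. If $\mu$ has a finite $p$-th moment, $p>1$, then $\E\Delta^{p-1}<\infty$.
\item[--] (Central limit theorem) If $\mu$ has a finite second moment, then $\frac1n\Var|Z_n|$ converges to some $\sigma^2\in(0,\infty)$, and $(|Z_n|-\ell n)/\sqrt n$ converges in law to $\mathcal N(0,\sigma^2)$.
\item[--] (Converse) If the second moment of $\mu$ is infinite, there is no real sequence $(a_n)$ for which $(|Z_n|-a_n)/\sqrt n$ is tight.
\end{itemize}
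\end{theo}

\begin{theo}\label{theo:examples}
Theorem \ref{theo:intro} applies to every finitely generated group that
\begin{enumerate}
\item is acylindrically hyperbolic, or
\item has positive first $\ell^2$-Betti number, or
\item is non-amenable and has an unbounded quasi-cocycle into $\ell^p(G)$ for some $1\le p<\infty$, or
\item has a Floyd boundary with at least three points.
\end{enumerate}
\end{theo}

The second class contains infinite torsion groups \cite{Os}, even residually finite ones \cite{LO}. Such groups are not acylindrically hyperbolic, and none of their elements is loxodromic in any action. For $p=2$, the third class consists of the finitely generated members of Thom's class $\mathcal D_{\rm reg}$ \cite{Th}.

Condition \eqref{eq:gauge} cannot be weakened. For every concave $W$ that violates it, $F_2\times\Z$ has an essential cocycle, and both the deviation inequality and the C.L.T. fail on this group (Proposition \ref{prop:sharp}). The assumption on the support of $\mu$ is relaxed in Theorem \ref{theo:final}.

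\medskip
\noindent\textbf{Context}

For hyperbolic groups, the C.L.T. under a second moment is due to Benoist and Quint \cite{BQ}. Choi combined the theory of \cite{MS} with Gou\"ezel's pivotal times \cite{Gou}. He proved the C.L.T. and its converse in hyperbolic spaces and Teichm\"uller spaces \cite{Ch1}. He also proved the C.L.T. under a second moment in the presence of strongly contracting isometries, and for word metrics on groups such as mapping class groups \cite{Ch2}. In these settings his polynomial deviation inequalities have a better exponent than ours. For word metrics on an arbitrary acylindrically hyperbolic group, we know of no published C.L.T. that goes below the exponential moment of \cite{MS}.

Goldsborough and Sisto \cite{GS} proved a C.L.T. for groups quasi-isometric to certain acylindrically hyperbolic groups. Chawla, Choi, He and Rafi \cite{CCHR} proved one for groups of exponential growth containing a superlinear-divergent quasi-geodesic, under a moment of order $p>2$. These arguments start from geodesics with a quantitative contraction or divergence property. No such geodesic appears in our hypothesis or in our proof.

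Quasi-cocycles on acylindrically hyperbolic groups were constructed by Hamenst\"adt \cite{Ham}, Hull and Osin \cite{HO}, and Bestvina, Bromberg and Fujiwara \cite{BBF}.

\medskip
\noindent\textbf{From quasi-cocycles to deviation inequalities}

We evaluate the function $q(Z_n)$ at the points $Z_0,\dots,Z_n$ of the path itself. If $q$ is essential, then (after a translation) a positive proportion of these values is bounded away from zero. On the other hand, $q(Z_n)$ can be computed along any other path $\gamma$ from $id$ to $Z_n$. It is then a sum of terms concentrated near $\gamma$, plus one defect for each triangle of a dyadic triangulation of $\gamma$.

We do not know where these defects are located. However, up to translation there are only $e^{O(r)}$ triangles of diameter $r$. Non-amenability therefore prevents the walk from collecting more than $O(W(r))$ from any one of them, wherever it is placed. Condition \eqref{eq:gauge}, familiar from the subadditive lemma of de Bruijn and Erd\H os \cite{dBE}, makes the total contribution of the large triangles small. Hence a path of length $O(n)$ from $id$ to $Z_n$ has to come within bounded distance of the middle of the walk.

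A second moment for $\mu$ gives only a first moment for the Gromov products, whereas the general C.L.T. of \cite{MS} requires a second moment. We show that domination by an integrable variable is enough (Theorem \ref{theo:clt}). We use the dyadic decomposition of \cite{MS}, and add an estimate of the covariances between its levels.

Two other ideas come from \cite{MS}: the use of trivial increments to bound the variance from below, and the passage from superlinear divergence to tracking. The averaging in Lemma \ref{lm:zero} is related to the construction of harmonic representatives of quasimorphisms \cite{BM,BH}.

\medskip
\noindent\textbf{Organization of the paper}

Part \ref{part:using} is probabilistic. Section \ref{sec:rw} defines a pathwise deviation inequality, and Section \ref{sec:clt} derives the C.L.T. and its converse from it. Part \ref{part:getting} proves this inequality. Section \ref{sec:prelim} has preliminary estimates, Section \ref{sec:progress} the lower bound along the walk, and Section \ref{sec:dev} the comparison with other paths. Section \ref{sec:examples} treats the examples and the optimality of \eqref{eq:gauge}. The results are assembled in Section \ref{sec:final}.

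\part{Using pathwise deviation inequalities}\label{part:using}

\section{Random walks and pathwise deviation inequalities}\label{sec:rw}

In this part, $G$ may be any countable group with a left-invariant metric $d$. Let $(X_j)_{j\in\Z}$ be independent with law $\mu$. Define $Z_j$ for all $j\in\Z$ by $Z_0=id$ and $Z_j=Z_{j-1}X_j$. Let $\theta$ be the shift, so that $X_j\circ\theta=X_{j+1}$. We write
$$Q_n=|Z_n|,\qquad \Psi_{n,m}=Q_n+Q_m\circ\theta^n-Q_{n+m}=2(id,Z_{n+m})_{Z_n},\qquad \Delta=\sup_{n,m\ge0}(Z_{-n},Z_m)_{id}.$$
Then
\begin{equation}\label{eq:dom}
0\le\Psi_{n,m}\le2\Delta\circ\theta^n .
\end{equation}
Let $v=1+\E|X_1|$. The influence of long jumps is measured by
$$Y_+=\sup_{n\ge0}\sum_{0<j\le n}(|X_j|-v),\qquad Y_-=\sup_{n\ge0}\sum_{-n<j\le0}(|X_j|-v).$$

\begin{df}\label{df:pathwise}
The measure $\mu$ satisfies the \textbf{pathwise deviation inequality} if, for each $\eps\in(0,1)$, there are a constant $C$ and sets $\mathcal E_n\subseteq G^n$ with $\mu^{\otimes n}(\mathcal E_n)\le Ce^{-n/C}$ such that every sequence of increments satisfies
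\begin{equation}\label{eq:pathwise}
\Delta\le C+vT+\min(Y_-,Y_+)+\eps(Y_-+Y_+).
\end{equation}
Here $T$ is the supremum of $b-a$ over all $a<b$ with $a\le0\le b$ and $(X_{a+1},\dots,X_b)\in\mathcal E_{b-a}$. We set $T=0$ if there is no such pair.
\end{df}

The variable $T$ has an exponential tail, because
\begin{equation}\label{eq:T}
\P[T\ge t]\le\sum_{n\ge t}(n+1)\,\mu^{\otimes n}(\mathcal E_n)\qquad(t\ge1).
\end{equation}

We use the following classical facts about the supremum $Y$ of the partial sums of i.i.d.\ real variables $\xi_j$ with negative mean.
\begin{itemize}
\item $Y$ is almost surely finite.
\item If $\xi_1$ has a finite exponential moment, so does $Y$. (Apply Doob's inequality to an exponential supermartingale.)
\item If $\E|\xi_1|^p<\infty$ with $p>1$, then $\E Y^{p-1}<\infty$ \cite{KW}.
\item $\E Y\le\Var(\xi_1)/(2|\E\xi_1|)$ (Kingman's bound \cite{Kin}).
\end{itemize}
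The first three, together with \eqref{eq:pathwise} and \eqref{eq:T}, give the next lemma.

\begin{lm}\label{lm:moments}
Assume the pathwise deviation inequality. Then $\Delta$ is almost surely finite. It has a finite exponential moment if $\mu$ does, and a finite $(p-1)$-th moment if $\mu$ has a finite $p$-th moment, $p>1$.\qed
\end{lm}

\section{Central limit theorems}\label{sec:clt}

This section proves the following three results.

\begin{theo}\label{theo:clt}
Suppose that $\E|X_1|^2\le\chi$ and $\E\Delta\le\chi$ for some $\chi\ge1$. Then $\Var Q_n\le Cn$, where $C$ depends only on $\chi$. Moreover $\frac1n\Var Q_n$ has a limit $\sigma^2$, and $(Q_n-\ell n)/\sqrt n$ converges in law to $\mathcal N(0,\sigma^2)$.
\end{theo}

\begin{prop}\label{prop:positive}
In Theorem \ref{theo:clt}, if $\ell>0$ and $\mu^{*r}(id)>0$ for some $r\ge1$, then $\sigma^2>0$.
\end{prop}

\begin{theo}\label{theo:converse}
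Suppose that $\mu$ satisfies the pathwise deviation inequality and has infinite second moment. Then $(Q_n-a_n)/\sqrt n$ is not tight, for any choice of $(a_n)$.
\end{theo}

\subsection{Covariances between dyadic levels: proof of Theorem \ref{theo:clt}}

In this proof the constants $C$ depend only on $\chi$.

\emph{Moments of the defects.} Put
$$\beta_j=2^{-j}+2^j\,\E\big[\min(2^{-j}\Delta,1)^{3/2}\big]\qquad(j\ge0).$$
For $x\ge0$ we have $\sum_j2^j\min(2^{-j}x,1)^{3/2}\le6x$. Hence $\sum_j\beta_j\le C$.

Let $n,m\le2^j$. We have $\Psi_{n,m}\le2\min(Q_n,Q_m\circ\theta^n)$. The two variables in the minimum are independent, and each is at most a sum of step lengths whose mean and variance are at most $\chi2^j$. By Chebyshev's inequality,
$$\P[\Psi_{n,m}>t]\le(16\chi2^j/t^2)^2\qquad\text{for }t\ge4\chi2^j .$$
We use \eqref{eq:dom} for smaller $t$ and integrate. For $3/2\le p\le3$ this gives
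\begin{equation}\label{eq:psi}
\E\Psi_{n,m}^p\le\E\big[\min(2\Delta,4\chi2^j)^p\big]+C2^{j(p-2)}\le C2^{j(p-1)}\beta_j .
\end{equation}

\emph{Covariances.} Now fix any $n$. Write $\psi_j=\Psi_{2^j,2^j}$ and
$$U_j=\sum_{0\le i<\lfloor n2^{-j-1}\rfloor}\psi_j\circ\theta^{i2^{j+1}} .$$
The terms of $U_j$ correspond to the dyadic intervals of length $2^{j+1}$ contained in $[0,n]$, and they are i.i.d. Let $j\le k$. A term of $U_k$ is independent of the terms of $U_j$, except for the $2^{k-j}$ terms whose intervals lie inside its own. By H\"older's and Rosenthal's inequalities, and then by \eqref{eq:psi},
\begin{align*}
|\Cov(U_j,U_k)|&\le Cn2^{-k}\|\psi_k\|_{3/2}\big(2^{(k-j)/2}\|\psi_j\|_2+2^{(k-j)/3}\|\psi_j\|_3\big)\\
&\le Cn\big(2^{-k/6}+2^{-(k-j)/3}\beta_k^{2/3}\beta_j^{1/3}\big).
\end{align*}
Since $\beta_k^{2/3}\beta_j^{1/3}\le\beta_j+\beta_k$, summing over $M\le j\le k$ yields
\begin{equation}\label{eq:levels}
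\Var\Big(\sum_{j\ge M}U_j\Big)\le n\eps_M,\qquad\text{where }\ \eps_M=C\sum_{k\ge M}\big((k+1)2^{-k/6}+\beta_k\big)\xrightarrow[M\to\infty]{}0 .
\end{equation}

\emph{Approximation by independent sums.} Write $n=2^{j_1}+\dots+2^{j_r}+n'$ with $j_1>\dots>j_r\ge M$ and $0\le n'<2^M$. Cut $[0,n]$, from left to right, into intervals of these lengths. The $i$-th cut produces a shift of a defect $\Psi_{2^{j_i},m}$ with $m<2^{j_i}$. Then halve each of the first $r$ intervals repeatedly, down to length $2^M$. We obtain
$$Q_n=\sum_{0\le i<\lfloor n2^{-M}\rfloor}Q_{2^M}\circ\theta^{i2^M}-\sum_{j\ge M}U_j+R_n,\qquad \|R_n\|_2\le\chi2^M+C\sum_{2^j\le n}2^{j/2}\beta_j^{1/2}.$$
Taking $M=0$ gives $\Var Q_n\le Cn$.

For fixed $M$ we have $\|R_n\|_2=o(\sqrt n)$, since $\beta_j\to0$. So $(Q_n-\E Q_n)/\sqrt n$ is within $\sqrt{\eps_M}+o(1)$ in $L^2$ of a normalized centered i.i.d.\ sum. The variance of that sum tends to $\sigma_M^2=2^{-M}\Var Q_{2^M}$, and its law tends to $\mathcal N(0,\sigma_M^2)$. Letting $M\to\infty$, we see that $\sigma_M^2$ and $\frac1n\Var Q_n$ have a common limit $\sigma^2$, and that $(Q_n-\E Q_n)/\sqrt n$ converges in law to $\mathcal N(0,\sigma^2)$.

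Finally, by \eqref{eq:dom}, the sequence $\E Q_n$ is subadditive and $\E Q_n-2\chi$ is superadditive. Hence $0\le\E Q_n-\ell n\le2\chi$.\qed

\subsection{Lower bound on the variance: proof of Proposition \ref{prop:positive}}

Let $p=\mu^{*r}(id)$. We have $p<1$ because $\ell>0$. Write $\mu^{*r}=p\delta_{id}+(1-p)\nu$. Then $Z_{rn}$ has the law of the $\nu$-walk at an independent binomial time with parameters $(n,1-p)$. Put $n'=n+\lfloor\sqrt n\rfloor$. By the local limit theorem, the total variation distance between the binomial laws for $n$ and for $n'$ stays bounded away from $1$. The same is then true of the laws of $Q_{rn}$ and $Q_{rn'}$.

Let $x_n=\ell r(n+\sqrt n/2)$. If $\sigma=0$, then $\P[Q_{rn}\le x_n]\to1$ and $\P[Q_{rn'}\le x_n]\to0$. This is a contradiction.\qed

\subsection{Necessity of the second moment: proof of Theorem \ref{theo:converse}}

We truncate the steps and show that $Q_n$ remains correlated with the total length of the long ones.

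Let $p(t)=\P[|X_1|>t]$, which is positive for all $t$. Let $\mu_t$ be $\mu$ conditioned on $\{|x|\le t\}$. A subscript $t$ refers to the walk driven by $\mu_t$. Put $V=\E_t|X_1|^2$. Then $V\le vt$, and $V\to\infty$ as $t\to\infty$.

There are arbitrarily large $t$ with $p(t/2)\ge\frac32p(t)$. Otherwise $p(2^j)$ would be at least a positive multiple of $(2/3)^j$, and the first moment would be infinite. We let $t\to\infty$ along such values. For them,
$$V\ge(t/2)^2\big(p(t/2)-p(t)\big)\ge t^2p(t)/8 .$$
Let $N=\lceil V\rceil$, and let $n$ be the least multiple of $N$ with $nV\ge t^2$. Since $V\le vt$, we have $n=O(t^2/V)$, and so $np(t)=O(1)$. Therefore
\begin{equation}\label{eq:density}
\mu_t^{\otimes n}\le(1-p(t))^{-n}\mu^{\otimes n}\le O(1)\,\mu^{\otimes n}.
\end{equation}

\emph{Upper bound on the variance.} We use \eqref{eq:pathwise} with $\eps=1/16$, keeping the $v$, $C$ and $\mathcal E_m$ of $\mu$. For large $t$ and all $m$ we have $\mu_t^{\otimes m}(\mathcal E_m)\le Ce^{-m/(2C)}$. So $\E_tT^2=O(1)$, by \eqref{eq:T}. Since $\E_t|X_1|\le v-1$, Kingman's bound gives $\E_tY_\pm\le V/2$. Hence $\E_t\Delta=O(N)$. Also $\E_t[(Q_N/N)^2]\le v^2+1$. Thus Theorem \ref{theo:clt} applies to the measure $\mu_t^{*N}$ and the metric $d/N$, with $\chi$ independent of $t$. It gives
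\begin{equation}\label{eq:vart}
\Var_tQ_n=O(nV).
\end{equation}

\emph{Lower bound on a covariance.} Fix $B$ so that $f(x)=|x|\mathbf 1_{|x|>B}$ has mean at most $1/32$ under $\mu$, and hence under $\mu_t$. For $1\le k\le n$,
$$Q_n=Q_{k-1}+|X_k|+Q_{n-k}\circ\theta^k-D_k,\qquad D_k=\Psi_{k-1,1}+\Psi_{k,n-k}\ge0 .$$
The variable $Y'=Y_-\circ\theta^{k-1}+Y_+\circ\theta^k$ is independent of $X_k$, and $\E_tY'\le V$. After a shift by $k-1$ or by $k$, the quantity $\min(Y_-,Y_+)$ is at most $Y'$, and $Y_-+Y_+$ is at most $Y'+|X_k|$. By \eqref{eq:dom} and \eqref{eq:pathwise},
$$D_k\le4C+2v(T\circ\theta^{k-1}+T\circ\theta^k)+8Y'+|X_k|/4 .$$
Using Cauchy--Schwarz for the terms with $T$, we get $\E_t[D_kf(X_k)]\le O(\sqrt V)+V/4+V/4$. Moreover $\Cov_t(|X_k|,f(X_k))=V-O(1)$. So, for large $t$ and all $k$,
\begin{equation}\label{eq:cov}
\Cov_t(Q_n,f(X_k))\ge\Cov_t(|X_k|,f(X_k))-\E_t[D_kf(X_k)]\ge V/3 .
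\end{equation}

\emph{Conclusion.} Put
$$A=\frac{Q_n-\E_tQ_n}{\sqrt{nV}},\qquad F=\frac1{\sqrt{nV}}\sum_{k=1}^n\big(f(X_k)-\E_tf(X_k)\big).$$
By \eqref{eq:cov}, $\E_t[AF]\ge1/3$. Also $\E_tF^4\le t^2/(nV)+3\le4$.

Suppose that $(Q_m-a_m)/\sqrt m$ is tight under $\P$. By \eqref{eq:density}, $(Q_n-a_n)/\sqrt{nV}$ tends to $0$ in $\P_t$-probability. This variable differs from $A$ by a constant, and $A$ is centered and bounded in $L^2$ by \eqref{eq:vart}. It follows that $A\to0$ in probability, and hence in $L^{4/3}$. By H\"older's inequality $\E_t[AF]\to0$, a contradiction.\qed

\part{Getting pathwise deviation inequalities}\label{part:getting}

\section{Preliminaries}\label{sec:prelim}

From now on $d$ is the word metric of $S$. We put $\kappa=\#S+1$, so the ball $B_r$ of radius $r$ about $id$ has at most $\kappa^r$ elements. In Sections \ref{sec:prelim}--\ref{sec:dev}, the measure $\mu$ has a finite first moment, and its support generates a non-amenable subgroup.

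\begin{df}\label{df:nonel}
Such a measure is \textbf{non-elementary} if some quasi-cocycle on $G$ is essential on the semigroup generated by its support.
\end{df}

Non-amenability provides $C_0$ and $\rho\in(0,1)$ with
\begin{equation}\label{eq:kesten}
\P[Z_n=g]\le C_0\rho^n\qquad\text{for all }n\ge0,\ g\in G.
\end{equation}
We recall why no symmetry is needed. Let $H$ be the subgroup generated by the support, and suppose that convolution by $\mu$ has spectral radius $1$ on $\ell^2(H)$. It then has an approximate eigenvalue $z$ of modulus one, with unit approximate eigenvectors $u_i$. These satisfy $\sum_x\mu(x)\|xu_i-zu_i\|_2^2\to0$. So the $|u_i|$ are almost invariant, and $H$ is amenable.

\subsection{Quasi-cocycles}

Fix a quasi-cocycle $q$ with gauge $W$, and put $w(t)=W(t)/t$. The function $w$ is non-increasing. By \eqref{eq:gauge}, $\sum_nw(a^n)<\infty$ for every $a>1$. For every integer $N\ge1$,
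\begin{equation}\label{eq:level}
\#\{g:|u(g)|>\|u\|_W\,w(N)\}<N .
\end{equation}
We may redefine $q(id)$ to be $0$. Set
$$c(x,y)=x\,q(x^{-1}y),\qquad\delta(x,y,z)=c(x,y)+c(y,z)-c(x,z).$$
Both maps are $G$-equivariant. We rescale $q$ so that $\|\delta(x,y,z)\|_W\le1$ for all $x,y,z$, and $\|q(s)\|_W\le1$ for $s\in S$. By induction,
\begin{equation}\label{eq:lip}
\|c(x,y)\|_W\le2d(x,y).
\end{equation}

\subsection{Decay along the walk}

\begin{lm}\label{lm:decay}
There is a summable sequence $(\omega_j)_{j\ge0}$ with the following property. If $a\le b$ and either $k\le a$ or $k\ge b$, then for every $g\in G$,
$$\E\,|c(Z_a,Z_b)(Z_kg)|\le\sum_{j=a}^b\omega_{|j-k|}.$$
\end{lm}

\begin{proof}
Let $\xi$ be a random element of $G$ whose atoms have mass at most $C_0\rho^n$, and let $N=\lceil\rho^{-n}\rceil$. Treating the set in \eqref{eq:level} and its complement separately, we get
$$\E|u(\xi)|\le\|u\|_W\big(C_0\rho^nW(N)+w(N)\big)\le(2C_0+1)\,w(\rho^{-n})\,\|u\|_W .$$
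Suppose $k\le a$. Then $c(Z_a,Z_b)$ is the sum, over $a\le j<b$, of
$$c(Z_j,Z_b)-c(Z_{j+1},Z_b)=c(Z_j,Z_{j+1})-\delta(Z_j,Z_{j+1},Z_b)=:Z_ju_j .$$
The function $u_j$ depends only on $X_{j+1},\dots,X_b$, and $\E\|u_j\|_W\le2\E|X_1|+1\le2v$. It is evaluated at $Z_j^{-1}Z_kg$. This point is independent of $u_j$, and its atoms have mass at most $C_0\rho^{j-k}$. So we may take $\omega_n=2v(2C_0+1)w(\rho^{-n})$.

If $k\ge b$, argue in the same way with $Z_ju_j=c(Z_a,Z_j)-c(Z_a,Z_{j-1})$ for $a<j\le b$.
\end{proof}

We write $\Omega(t)=\sum_{j\ge t}\omega_j$, which tends to $0$.

\section{Linear progress for the quasi-cocycle}\label{sec:progress}

The mass of $q(Z_n)$ along the path is measured by
$$s_n(g)=\frac1n\sum_{k=0}^{n-1}\E\min\big(1,|q(Z_n)(Z_kg)|\big).$$

\begin{prop}\label{prop:signal}
If $q$ is essential on the semigroup generated by the support of $\mu$, then $\limsup_ns_n(g)>0$ for some $g\in G$.
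\end{prop}

The proof rests on the following lemma, in which $q$ is not assumed to be essential.

\begin{lm}\label{lm:zero}
Suppose that $s_n(g)\to0$ for every $g$. Then there is a function $h:G\to\R$, tending to $0$ at infinity, such that
$$q(x)=h-xh+e_x$$
for every $x$ in the semigroup generated by the support of $\mu$. Here $e_x$ is a pointwise limit of averages of signed sums of three values of $\delta$. In particular $\|e_x\|_W\le3$.
\end{lm}

\begin{proof}
For $m\ge t$ we have $q(Z_m)=q(Z_t)-\delta(id,Z_t,Z_m)+c(Z_t,Z_m)$. By \eqref{eq:lip} and Lemma \ref{lm:decay}, for all $m,t\ge0$ we can thus write
\begin{equation}\label{eq:split}
q(Z_m)=u+u',\qquad\|u\|_W\le1+2\sum_{j=1}^t|X_j|,\qquad\sup_g\E|u'(g)|\le\Omega(t).
\end{equation}
(Take $u'=0$ if $m<t$.) Since $t$ is arbitrary, the variables $q(Z_m)(g)$ are uniformly integrable.

Let $k$ be uniform in $\{0,\dots,n-1\}$ and independent of the walk. Put $\xi_n=Z_{-k}$ and $\zeta_n=Z_{n-k}$. Along a subsequence, $\E q(\zeta_n)$ converges pointwise to a function $h$. By \eqref{eq:split}, for every finite non-empty set $A$ and every $t$,
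$$\frac1{\#A}\sum_{g\in A}|h(g)|\le(1+2vt)\,w(\#A)+\Omega(t).$$
So $\{|h|\ge\eps\}$ is finite for every $\eps>0$.

Let $x$ satisfy $\mu^{*r}(x)>0$, where $r\ge0$. For a fixed $k<n$, condition on $X_{k+1}\cdots X_{k+r}=x$. The pair $(Z_k^{-1},Z_k^{-1}Z_{n+r})$ then has the law of $(Z_{-k},xZ_{n-k})$. Also $q(Z_{n+r})(Z_kg)=c(Z_k^{-1},Z_k^{-1}Z_{n+r})(g)$. Therefore, for each $g$,
$$\mu^{*r}(x)\;\E\min\big(1,|c(\xi_n,x\zeta_n)(g)|\big)\le\frac{n+r}n\,s_{n+r}(g)\longrightarrow0 .$$
This applies in particular to $r=0$ and $x=id$. By the definition of $\delta$,
$$c(\xi_n,x\zeta_n)-c(\xi_n,\zeta_n)=q(x)+xq(\zeta_n)-q(\zeta_n)-e_{x,n},$$
where $e_{x,n}=\delta(\xi_n,id,x\zeta_n)+\delta(id,x,x\zeta_n)-\delta(\xi_n,id,\zeta_n)$. At each $g$, the left side tends to $0$ in probability and the right side is uniformly integrable. Taking expectations and passing to the limit along the subsequence proves the lemma.
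\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:signal}]
Suppose not, and apply Lemma \ref{lm:zero}. For $x$ in the semigroup and $\eps>0$,
$$\#\{|q(x)|\ge\eps\}\le2\,\#\{|h|\ge\eps/3\}+\#\{|e_x|\ge\eps/3\}.$$
By \eqref{eq:level}, the right side is bounded independently of $x$. So $q$ is not essential on the semigroup.
\end{proof}

\section{Deviation from quasi-geodesics}\label{sec:dev}

A \textbf{path} is an edge path $\gamma=(\gamma_i)$ in the Cayley graph. It is a $D$-\textbf{quasi-geodesic} if $|i-j|\le D\,d(\gamma_i,\gamma_j)+D$ for all $i,j$. Let $\Delta_D$ be the supremum of $d(id,\gamma)$ over all $n,m\ge0$ and all $D$-quasi-geodesics $\gamma$ from $Z_{-n}$ to $Z_m$. The Gromov product $(x,y)_{id}$ is at most the distance from $id$ to any geodesic from $x$ to $y$. Hence $\Delta\le\Delta_1$.

\begin{theo}\label{theo:track}
Let $\mu$ be non-elementary and let $D\ge1$. Then the property in Definition \ref{df:pathwise} holds with $\Delta_D$ in place of $\Delta$. In particular, $\mu$ satisfies the pathwise deviation inequality.
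\end{theo}

Throughout this section, $q$ is essential on the semigroup generated by the support of $\mu$. Replacing every $q(x)$ by its right translate $q(x)(\,\cdot\,g)$ preserves all the properties of $q$. By Proposition \ref{prop:signal}, we may therefore assume that, for some $\alpha>0$,
\begin{equation}\label{eq:alpha}
s_M(id)\ge4\alpha\qquad\text{for infinitely many }M.
\end{equation}

\subsection{Good times}

For each $u$ with $\|u\|_W<\infty$, choose sets $A_0(u)\subset A_1(u)\subset\cdots$, where $A_t(u)$ consists of $2^t$ points at which $|u|$ is largest. Outside $A_t(u)$ we have $|u|\le\|u\|_Ww(2^t)$. For integers $t\ge0$, let
$$\mathcal U_t=\{q(y),\ \delta(id,y,z):y,z\in B_t\},\qquad F_t=B_t\cup\bigcup_{u\in\mathcal U_t}\big\{g^{-1}g':g,g'\in A_t(u)\cup\{id\}\big\}.$$
The sets $F_t$ are symmetric and increase with $t$, and $\#F_t\le9(2\kappa)^{2t}$.

Let $\lambda$ be a positive integer. Consider a time interval $[k,l]$ of length $j=l-k\ge1$, and put $t=\lfloor j/\lambda\rfloor$. We call it \textbf{exceptional} if one of the following holds:
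\begin{itemize}
\item $Z_k^{-1}Z_l\in F_t$;
\item $|c(Z_k,Z_m)(Z_l)|>2d(Z_k,Z_m)\,w(2^t)$ for some $m\in[k,k+j/2]$;
\item $|c(Z_m,Z_l)(Z_k)|>2d(Z_m,Z_l)\,w(2^t)$ for some $m\in[l-j/2,l]$.
\end{itemize}
This event depends only on $X_{k+1},\dots,X_l$. In the second case, given $m$ and $X_{k+1},\dots,X_m$, there are fewer than $2^t$ possible values of $Z_m^{-1}Z_l$, by \eqref{eq:level} and \eqref{eq:lip}. The third case is symmetric. By \eqref{eq:kesten}, the interval is exceptional with probability at most
$$9(2\kappa)^{2t}C_0\rho^j+2(j+1)2^tC_0\rho^{j/2}.$$
We fix $\lambda$ so large that this is at most $C_1\rho^{j/4}$ for some constant $C_1$.

Let $n,K\ge1$ be integers. A time $k\in[0,n]$ is \textbf{bad} if it is an endpoint of an exceptional subinterval of $[0,n]$ of length at least $K$. Otherwise it is \textbf{good}.

\begin{lm}\label{lm:bad}
For every $\eta>0$ there are $K$ and $C$ such that, for all $n$, there are more than $\eta n$ bad times with probability at most $e^{-n/C}$.
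\end{lm}

\begin{proof}
Suppose there are more than $\eta n$ bad times. Cover them by a minimal family of exceptional intervals of length at least $K$, and order it from left to right. The odd-numbered intervals are pairwise disjoint, and so are the even-numbered ones. One of these two families covers at least $\eta n/2$ integers, so its total length is at least $\eta n/4$.

Disjoint intervals are exceptional independently of each other. A union bound over families of disjoint intervals, with lengths $j_i\ge K$ and $\sum j_i\ge\eta n/4$, bounds the probability by
$$\rho^{\eta n/32}\sum_{\text{families}}\ \prod_iC_1\rho^{j_i/8}\le\rho^{\eta n/32}\Big(1+\sum_{j\ge K}C_1\rho^{j/8}\Big)^n .$$
This decays exponentially if $K$ is large.
\end{proof}

The rest of this subsection is deterministic. Let $I$ be the set of good times, and define the seminorm
$$[u]=\sum_{k\in I}|u(Z_k)| .$$
By definition, every $k\in I$ has the following two properties.
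\begin{itemize}
\item[(G1)] If $l\in[0,n]$ and $Z_k^{-1}Z_l\in F_t$, then $|k-l|<K+\lambda t$.
\item[(G2)] If $[a,b]\subseteq[0,n]$ is at distance $j\ge\max(K,b-a)$ from $k$, then
$$|c(Z_a,Z_b)(Z_k)|\le2d(Z_a,Z_b)\,w(2^{\lfloor j/\lambda\rfloor}).$$
\end{itemize}
Put
$$\tau(t)=(K+\lambda t)\,w(2^t)+\lambda\sum_{i\ge t}w(2^i),\qquad\Theta(t)=\sum_{i\ge0}w(2^it).$$
Both tend to $0$ as $t\to\infty$, because the sequence $w(2^i)$ is non-increasing and summable.

\begin{lm}\label{lm:det}
There is a constant $C_K$, independent of $n$ and of the trajectory, such that the following hold.
\begin{enumerate}
\item For $u\in\mathcal U_t$ and any $x\in G$,
$$\sum_{k\in I,\ x^{-1}Z_k\notin A_t(u)}|u(x^{-1}Z_k)|\le\tau(t)\|u\|_W .$$
\item If $r\ge0$ is an integer and $d(x,y),d(x,z)\le r$, then $[\delta(x,y,z)]\le C_KW(r)$.
\item If $x_0,\dots,x_m\in G$ and $\sum_id(x_i,x_{i+1})\le L$, where $L>0$, then
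$$\Big[c(x_0,x_m)-\sum_{i=0}^{m-1}c(x_i,x_{i+1})\Big]\le C_K\,L\,\Theta(L/m).$$
\end{enumerate}
\end{lm}

\begin{proof}
1) For $i\ge t$, let $N_i$ be the number of $k\in I$ with $x^{-1}Z_k\in A_i(u)$. If $k$ and $l$ are two such times, then $Z_k^{-1}Z_l\in F_i$, whatever $x$ is. By (G1), $N_i\le K+\lambda i$. The function $u$ vanishes outside $\bigcup_iA_i(u)$. So the sum is at most $\|u\|_W$ times
$$\sum_{i\ge t}(N_{i+1}-N_i)\,w(2^i)\le\sum_{i\ge t}N_{i+1}\big(w(2^i)-w(2^{i+1})\big)\le\tau(t).$$

2) The defect is zero if $r=0$. If $r\ge1$, write $\delta(x,y,z)=xu$, with $u\in\mathcal U_r$ and $\|u\|_W\le1$. At most $K+\lambda r$ good times satisfy $x^{-1}Z_k\in A_r(u)$. By (G1) with $t=0$, each point of $G$ is visited at no more than $K$ good times. Together with item 1, this gives
$$[xu]\le KW(K+\lambda r)+\tau(r)\le K(K+\lambda)W(r)+\sup\tau .$$
This suffices, since $W(r)\ge W(1)>0$.

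3) Let $2^{p-1}<m\le2^p$. Extend the sequence to $2^p$ steps by repeating $x_m$, and halve it repeatedly. The function to be estimated is then a signed sum of defects, with $2^i$ triangles at level $i$, for $0\le i<p$. The triangles of one level are spanned by consecutive subsequences, whose lengths add up to at most $L$. By item 2 and the concavity of $W$, level $i$ contributes at most
$$C_K2^iW(L/2^i)=C_KL\,w(L/2^i)\le C_KL\,w(2^{p-1-i}L/m).$$
Summing over $i$ gives the claim.
\end{proof}

\subsection{Superlinear divergence of sample paths}

\begin{prop}\label{prop:div}
For every integer $\Lambda\ge1$ there are $R$ and $C$ such that, for all $n$, the following holds with probability at least $1-Ce^{-n/C}$.
\begin{itemize}
\item[$(*)$] If $\sum_{j=1}^n|X_j|\le\Lambda n$, then every path from $Z_0$ to $Z_n$ of length at most $\Lambda n$ comes within distance $R$ of a point $Z_k$, $0<k<n$, such that $d(Z_k,\{Z_0,Z_n\})>2R$.
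\end{itemize}
\end{prop}

\begin{proof}
\emph{Choice of constants.} Let $\eta=\alpha/5$, and take $K$ from Lemma \ref{lm:bad}. By \eqref{eq:alpha}, we can choose $M\ge K$ with
$$s_M(id)\ge4\alpha,\qquad C_K\Lambda\,\Theta(M/2)\le\eta,\qquad\frac4M\sum_{j=0}^M\Omega(j)\le\alpha .$$
Next choose integers $t\ge\Lambda M$ and $N\ge1$ with
$$2\Lambda\,\tau(t)\le\eta,\qquad4\Lambda\sum_{j\ge N}w(2^{\lfloor j/\lambda\rfloor})\le\eta .$$
Let $R=\max\{|g|:g\in F_t\}$. We may assume that $n$ is large compared with all these constants.

\emph{A lower bound.} Cut $[0,n]$ into $m=\lceil n/M\rceil$ blocks $[n_i,n_{i+1}]$, where $n_i=\min(iM,n)$. Put $c_i=c(Z_{n_i},Z_{n_{i+1}})$. Let $J$ be the set of integers in $[n/4,3n/4]$. For $k\in J$, let $i(k)=\lfloor k/M\rfloor$ and
$$\Phi_k=\min\Big(1,\ \Big|\sum_{|i-i(k)|\le N}c_i(Z_k)\Big|\Big).$$
If $k=iM+r$ with $0\le r<M$, then Lemma \ref{lm:decay}, applied to the blocks other than the $i$-th, gives
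$$\E\Phi_k\ge\E\min\big(1,|q(Z_M)(Z_r)|\big)-2\Omega(r)-2\Omega(M-r).$$
The average of the right side over $r$ is at least $3\alpha$. So $\E\sum_{k\in J}\Phi_k\ge3\alpha n/2-O(1)$. Each increment affects at most $(2N+1)M$ of the variables $\Phi_k$, and these lie in $[0,1]$. By the bounded differences inequality,
\begin{equation}\label{eq:lower}
\sum_{k\in J}\Phi_k>\alpha n
\end{equation}
outside an event of exponentially small probability.

By Lemma \ref{lm:bad}, it now suffices to prove $(*)$ for trajectories that satisfy \eqref{eq:lower} and have at most $\eta n$ bad times.

\emph{An upper bound.} Suppose that $\sum_j|X_j|\le\Lambda n$, and let $\gamma$ be a path from $Z_0$ to $Z_n$ of length at most $\Lambda n$. We have $B_{2R}\subseteq F_{2R}$ and $n/4\ge K+2\lambda R$. So, by (G1), every $k\in I\cap J$ satisfies $d(Z_k,\{Z_0,Z_n\})>2R$. Assume, for a contradiction, that $d(Z_k,\gamma)>R$ for all $k\in I\cap J$.

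Cut $\gamma$ at points $Z_0=x_0,x_1,\dots,x_m=Z_n$ into $m$ possibly trivial pieces of length at most $\Lambda M$. Put $c'_i=c(x_i,x_{i+1})$. We apply Lemma \ref{lm:det}(3) to both sequences $(Z_{n_i})$ and $(x_i)$, with $L=\Lambda n$. Since $L/m\ge M/2$ and the sequences have the same endpoints,
\begin{equation}\label{eq:one}
\Big[\sum_ic_i-\sum_ic'_i\Big]\le2\eta n .
\end{equation}

We have $c'_i=x_iu_i$, where $u_i=q(x_i^{-1}x_{i+1})\in\mathcal U_t$. For $k\in I\cap J$, the element $x_i^{-1}Z_k$ has length greater than $R$. It thus lies outside $F_t$, which contains $A_t(u_i)$. By Lemma \ref{lm:det}(1) and \eqref{eq:lip},
\begin{equation}\label{eq:two}
\sum_{k\in I\cap J}\sum_i|c'_i(Z_k)|\le2\Lambda n\,\tau(t)\le\eta n .
\end{equation}

If $|i-i(k)|>N$, then $k$ is at distance at least $NM$ from the $i$-th block, so (G2) applies. For a given block, each distance occurs for at most two values of $k$. Hence
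\begin{equation}\label{eq:three}
\sum_{k\in I\cap J}\ \sum_{|i-i(k)|>N}|c_i(Z_k)|\le4\sum_id(Z_{n_i},Z_{n_{i+1}})\sum_{j\ge N}w(2^{\lfloor j/\lambda\rfloor})\le\eta n .
\end{equation}

By \eqref{eq:one}, \eqref{eq:two} and \eqref{eq:three}, we have $\sum_{k\in I\cap J}\Phi_k\le4\eta n$. The bad times add at most $\eta n$. So $\sum_{k\in J}\Phi_k\le\alpha n$, which contradicts \eqref{eq:lower}.
\end{proof}

\subsection{Main argument}

\begin{proof}[Proof of Theorem \ref{theo:track}]
Given $\eps$, put $\Lambda_0=v+v/\eps$. Apply Proposition \ref{prop:div} with an integer $\Lambda\ge D\Lambda_0+1$. Let $\mathcal E_n\subseteq G^n$ be the set of increments for which $(*)$ fails, and define $T$ accordingly. Put $r_0=2R+2DR+D$.

Let $\gamma$ be a $D$-quasi-geodesic from $Z_{-n}$ to $Z_m$. Let $a$ be the largest time in $[-n,0]$, and $b$ the smallest time in $[0,m]$, at which the walk is within distance $R$ of $\gamma$. We claim that
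\begin{equation}\label{eq:gap}
b-a\le\max\big(r_0,\ T,\ \eps(Y_-+Y_+)/v\big).
\end{equation}
Suppose not. Then
$$d(Z_a,Z_b)\le\sum_{a<j\le b}|X_j|\le v(b-a)+Y_-+Y_+\le\Lambda_0(b-a).$$
Join $Z_a$ to a nearest point of $\gamma$ by a geodesic. Follow $\gamma$, in either direction, to a point nearest to $Z_b$, and join that point to $Z_b$ by a geodesic. The resulting path has length at most
$$2R+D\big(\Lambda_0(b-a)+2R\big)+D\le\Lambda(b-a).$$
Since $b-a>T$, property $(*)$ holds on $[a,b]$. So this path comes within $R$ of some $Z_k$ with $a<k<b$ and $d(Z_k,\{Z_a,Z_b\})>2R$. Such a point is at distance greater than $R$ from the two connecting geodesics. It is therefore within $R$ of $\gamma$, contrary to the choice of $a$ and $b$. This proves \eqref{eq:gap}.

Finally,
$$d(id,\gamma)\le R+\min(|Z_a|,|Z_b|)\le R+v(b-a)+\min(Y_-,Y_+).$$
By \eqref{eq:gap}, this is at most $R+vr_0+vT+\min(Y_-,Y_+)+\eps(Y_-+Y_+)$.
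\end{proof}

\section{Groups with essential quasi-cocycles}\label{sec:examples}

The first three subsections prove Theorem \ref{theo:examples}.

\subsection{Acylindrically hyperbolic groups}\label{ssec:ah}

Let $G$ act acylindrically and non-elementarily on a hyperbolic space. Then $G$ contains a non-abelian free group, so it is non-amenable. A loxodromic element $f$ lies in a virtually cyclic, hyperbolically embedded subgroup $E$ \cite[Theorem 6.8]{DGO}.

Since $E$ has two ends, it has an infinite subset $A$, with infinite complement, such that $A\triangle xA$ is finite for all $x\in E$. The map $x\mapsto\mathbf 1_A-\mathbf 1_{xA}$ is a cocycle from $E$ to $\ell^2(E)\subseteq\ell^2(G)$. Each $\langle f\rangle$-orbit runs from one end of $E$ to the other. So the value of this cocycle at $f^n$ has modulus one on at least $n-O(1)$ points.

Hull and Osin \cite[Theorem 1.4]{HO} prove that a cocycle on a hyperbolically embedded subgroup, with values in a submodule of a normed $G$-module, extends to a quasi-cocycle on $G$ with values in that module. The extension of our cocycle is essential on $\{f^n:n\ge1\}$. This proves item 1.

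The same argument applies to the measures considered in \cite{MS}, whose semigroup contains two loxodromic elements generating a free group of rank two. Given a finite first moment, they are non-elementary in the sense of Definition \ref{df:nonel}.

\subsection{Quasi-cocycles into $\ell^p(G)$}

Let $G$ be non-amenable, and let $q:G\to\ell^p(G)$ be unbounded, with defect bounded in $\ell^p(G)$. We show that $q$ is essential. Let $\mu$ be uniform on $S$.

Suppose that $s_n(g)\to0$ for every $g$, and write $q(x)=h-xh+e_x$ as in Lemma \ref{lm:zero}. By convexity and Fatou's lemma, the $e_x$ are bounded in $\ell^p(G)$. So $h-sh\in\ell^p(G)$ for $s\in S$. By non-amenability, there is a constant $C$ such that every finitely supported $u$ satisfies
$$\|u\|_p\le C\sum_{s\in S}\|u-su\|_p .$$
Apply this to $u=(|h|-t)_+$, which satisfies $|u-su|\le|h-sh|$, and let $t\downarrow0$. We get $h\in\ell^p(G)$. Hence $q$ is bounded, a contradiction.

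So there are $g$ and $\alpha>0$ with $s_n(g)\ge4\alpha$ for infinitely many $n$. For these $n$, with probability at least $2\alpha$, there are at least $\alpha n$ times $k<n$ with $|q(Z_n)(Z_kg)|\ge\alpha$. By \eqref{eq:kesten}, with probability tending to one, $Z_k\ne Z_l$ for all $k,l\in[0,n]$ with $|k-l|\ge\sqrt n$. When both events occur, $|q(Z_n)|\ge\alpha$ on at least $\alpha n/(\sqrt n+1)$ points. Thus $q$ is essential, which proves item 3.

A finitely generated group with positive first $\ell^2$-Betti number is non-amenable and has an unbounded cocycle into $\ell^2(G)$ \cite{BV}. So item 2 follows from item 3.

\subsection{Floyd boundaries}

We use the following observation twice. Let $(a_j)_{j\ge1}$ be non-negative and non-increasing, and let $W_a$ be the piecewise linear function with $W_a(n)=a_1+\dots+a_n$. If $G$ is listed by increasing length, its $j$-th element $g$ satisfies $j\le\kappa^{|g|}$. Hence
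\begin{equation}\label{eq:radial}
\|u\|_{W_a}\le1\qquad\text{whenever }|u(g)|\le a_{\kappa^{|g|}}\text{ for all }g .
\end{equation}
Moreover, $W_a$ satisfies \eqref{eq:gauge} if and only if $\sum_ja_j/j<\infty$, that is, if and only if $\sum_ra_{\kappa^r}<\infty$.

Let $f$ be a Floyd function: it is positive, non-increasing and summable on the non-negative integers, and $\inf_rf(r+1)/f(r)>0$. Give length $f(r)$ to the edges at distance $r$ from $id$. Let $d_f$ be the resulting path metric, extended to the completion. The Floyd boundary is the set of added points.

Suppose that it has at least three points. By Karlsson \cite{Kar}, $G$ contains a non-abelian free group, and also an element $y$ such that $y^n$ and $y^{-n}$ converge to distinct boundary points $\xi_+$ and $\xi_-$. Put
$$\varphi(g)=d_f(g^{-1},\xi_-),\qquad q(x)=\varphi-x\varphi .$$
Then $q$ is a cocycle. For $s\in S$ we have $|q(s)(g)|\le d_f(g^{-1},g^{-1}s)\le Cf(|g|)$. Take $a_j=f(\lceil\log_\kappa j\rceil)$. Then $W_a$ is a gauge, and every $\|q(x)\|_{W_a}$ is finite by \eqref{eq:radial} and the cocycle identity. Finally,
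$$q(y^n)(y^i)=d_f(y^{-i},\xi_-)-d_f(y^{n-i},\xi_-)\longrightarrow-d_f(\xi_+,\xi_-)\ne0$$
as $i$ and $n-i$ tend to infinity. So $q$ is essential. This proves item 4.\qed

\subsection{Optimality of the gauge condition}

\begin{prop}\label{prop:sharp}
Let $W:[0,\infty)\to[0,\infty)$ be non-decreasing and concave, with $\sum W(n)/n^2=\infty$. Then the non-amenable group $F_2\times\Z$ has an essential cocycle $q$ with $\|q(x)\|_W<\infty$ for all $x$. This group carries a finitely supported, symmetric, generating measure for which the Gromov products are not tight and the C.L.T. fails.
\end{prop}

\begin{proof}
Use the standard generators. Let $a_j=W(j)-W(j-1)$, so that $\sum_ra_{\kappa^r}=\infty$. Put $\varphi(g)=\sum_{r=1}^{|g|}a_{\kappa^r}$ and $q(x)=\varphi-x\varphi$. By \eqref{eq:radial}, $\|q(s)\|_W\le1$ for $s\in S$. For each $g$, we have $q(x)(g)\to-\infty$ as $|x|\to\infty$. So $q$ is essential.

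Let the two coordinates perform independent lazy simple random walks. Word lengths and Gromov products are the sums of those of the coordinates. In $\Z$, the Gromov products $(0,Z_{2n})_{Z_n}$ are of order $\sqrt n$ with probability bounded below. Also, $(|Z_n|-\ell n)/\sqrt n$ converges in law to $\xi+|\xi'|$, where $\xi$ and $\xi'$ are independent non-degenerate centered Gaussian variables. By Cram\'er's decomposition theorem, this law is not Gaussian.
\end{proof}

\part{Conclusions}

\section{Statements of the main results}\label{sec:final}

The two parts combine as follows.

\begin{theo}\label{theo:final}
Let $G$ be a finitely generated group with a word metric, and let $\mu$ have a finite first moment. Assume that the support of $\mu$ generates a non-amenable subgroup, and that some quasi-cocycle on $G$ is essential on the semigroup generated by this support. Then:
\begin{enumerate}
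\item The variables $\Delta$ and $\Delta_D$, $D\ge1$, are almost surely finite. They have a finite exponential moment if $\mu$ does, and a finite $(p-1)$-th moment if $\mu$ has a finite $p$-th moment, $p>1$.
\item The sequence $(|Z_n|-a_n)/\sqrt n$ is tight for some $(a_n)$ if and only if $\mu$ has a finite second moment.
\item In that case $\E|Z_n|=\ell n+O(1)$, the limit $\sigma^2=\lim\frac1n\Var|Z_n|$ exists, and $(|Z_n|-\ell n)/\sqrt n$ converges in law to $\mathcal N(0,\sigma^2)$. If $\mu^{*r}(id)>0$ for some $r\ge1$, then $\sigma^2>0$.
\end{enumerate}
\end{theo}

\begin{proof}
Item 1 follows from Theorem \ref{theo:track} and Lemma \ref{lm:moments}, whose argument applies equally to $\Delta_D$. If the second moment is finite, then $\E\Delta<\infty$ and Theorem \ref{theo:clt} applies. If it is infinite, Theorem \ref{theo:converse} applies. By \eqref{eq:kesten}, $\P[|Z_n|\le an]\le C_0\kappa^{an}\rho^n$, which tends to $0$ for small $a>0$. So $\ell>0$, and Proposition \ref{prop:positive} gives the last assertion.
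\end{proof}

In view of \eqref{eq:dom}, Theorem \ref{theo:intro} is the case where the semigroup is all of $G$.

\begin{rmk}
We do not know whether the exponent $p-1$ in item 1 is optimal in this generality, or whether the converse holds when the first moment is infinite. We treat word metrics only, and not the other acylindrically intermediate metrics of \cite{MS}. Finally, our proof uses the equivariance of $q$. It therefore does not decide whether the C.L.T. holds on every group quasi-isometric to an acylindrically hyperbolic group.
\end{rmk}

\end{document}
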